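\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\dist}{\mathsf d}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\begin{document}

\begin{center}
{\large\bf Nearly K\"ahler six-manifolds with a large automorphism group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\footnotesize\sl\noindent{\bf Abstract} -- We determine the closed simply
connected six-manifolds which carry a strict nearly K\"ahler structure whose
automorphism group has dimension at least 7 or rank at least 3. They are the
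four homogeneous spaces of Butruille and the connected sums of $b$ copies of
$S^2\times S^4$ and $b+1$ copies of $S^3\times S^3$, for every $b\geq1$. Each of
these sums carries infinitely many such structures. The new structures are
invariant under a three-torus. They come from a Monge--Amp\`ere equation in
which the singular orbits appear as Dirac masses.\par}
\bigskip

\section{Introduction}

An almost Hermitian manifold $(M,g,J)$ is nearly K\"ahler when
$(\nabla_XJ)X=0$ for all $X$. In this paper NK means connected, six-dimensional,
nearly K\"ahler and not K\"ahler. Such a metric is Einstein, and we scale it so
that $\mathrm{Ric}=5g$. Its cone then has holonomy in $G_2$ \cite{Bar}.

Butruille \cite{But} proved that the simply connected homogeneous NK manifolds
are the 3-symmetric spaces $S^6$, $\CP^3$, $F(1,2)$ and $S^3\times S^3$. Later
work weakened the hypothesis of homogeneity. Podest\`a and Spiro \cite{PS} listed
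the possible actions of cohomogeneity one, and Foscolo and Haskins \cite{FH} found
inhomogeneous structures of this type on $S^6$ and $S^3\times S^3$. To our
knowledge no other closed simply connected example has been found. An NK manifold
is called \emph{toric} if a three-torus acts effectively on it by automorphisms.
Moroianu and Nagy \cite{MN} reduced the local toric problem to a
Monge--Amp\`ere equation, and Dixon \cite{Dix} described the orbit space in the
closed case. The only known closed simply connected toric example was the
homogeneous $S^3\times S^3$; see the introduction of \cite{RS}.

We extend Butruille's list to a class which contains both the homogeneous and the
toric manifolds. For $b\geq0$ put
\[
M_b=\#_b(S^2\times S^4)\ \#\ \#_{b+1}(S^3\times S^3),
\qquad\text{so that } M_0=S^3\times S^3 .
\]

\begin{theo}\label{main}
A closed simply connected six-manifold carries an NK structure whose automorphism
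group has dimension at least $7$ or rank at least $3$ if and only if it is
diffeomorphic to one of the following:
\begin{itemize}
\item $S^6$, $\CP^3$ or $F(1,2)$, and then the structure is the homogeneous one;
\item $M_b$ for some $b\geq0$, and then the structure is toric.
\end{itemize}
\end{theo}

\begin{theo}\label{infinite}
For every $b\geq1$, the manifold $M_b$ carries a sequence of toric NK structures
whose volumes tend to zero. In particular it carries infinitely many
non-isometric ones.
\end{theo}

Thus every integer $b\geq0$ is the second Betti number of a closed simply connected NK
manifold, and there are infinitely many diffeomorphism types of simply connected
links of $G_2$-cones. The examples come from the following statement. Let $\mu_0$
be the sum of the Dirac masses at the vertices of a regular tetrahedron
inscribed in $S^2$.

\begin{theo}\label{exist}
There is a neighbourhood $\mathcal U$ of $\mu_0$ in the Sobolev space
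$H^{-3/2}(S^2)$ with the following property. Let $k_1,\dots,k_l$ be distinct
primitive vectors of a lattice $\Lambda\subset\R^3$, such that
\[
\sum k_i=0\qquad\text{and}\qquad\sum|k_i|\,\delta_{k_i/|k_i|}\in\mathcal U .
\]
Then there is a closed NK manifold, toric under $\R^3/\Lambda$, with exactly $l$
non-free orbits, whose stabilisers are the circles $\R k_i/\Z k_i$. Its volume is
at most a universal constant times the covolume of $\Lambda$.
\end{theo}

Weak convergence of positive measures implies convergence in $H^{-3/2}(S^2)$. So
one may move the four masses and add as many masses of small total weight as one
likes. This is how the implicit function theorem can change the topology.

Theorem \ref{main} classifies the manifolds, not the toric metrics. We do not
prove that every set of distinct primitive vectors which spans $\R^3$ and has sum
zero occurs, nor that the vectors determine the metric.

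Section 2 shows that no other manifold can appear in Theorem \ref{main}. In
Section 3 we recall the equation of \cite{MN} and rewrite it near the hypersurface
where it degenerates. Section 4 sets up the problem around $S^3\times S^3$.
Section 5 turns weak solutions into smooth closed manifolds. As in the toric
$G_2$ geometry of Madsen and Swann \cite{MSw}, the model at a singular orbit is
that of Gibbons and Hawking \cite{GH}. Section 6 treats the linearised equation,
using the infinitesimal rigidity of $S^3\times S^3$ proved by Moroianu and
Semmelmann \cite{MS}. The theorems are proved in Section 7. Linear elliptic
theory is used as in \cite{GT}.

\section{Preliminaries}

An NK structure is the same as an $SU(3)$-structure $(\omega,\psi_+,\psi_-)$ with
\begin{equation}\label{NK}
d\omega=3\psi_+,\qquad d\psi_-=-2\omega\wedge\omega .
\end{equation}
It satisfies (see \cite[Section 4]{MNS})
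\begin{equation}\label{prolong}
\nabla_X\omega=\iota_X\psi_+,\qquad\nabla_X\psi_+=-X^\flat\wedge\omega .
\end{equation}
The tensors $J$, $g$, $\psi_-$ are smooth algebraic functions of the pair of
stable forms $(\omega,\psi_+)$ \cite{Hit}. For closed $M$ the group $\Aut M$ is
compact.

\begin{prop}\label{ranktwo}
Let $M$ be a closed simply connected NK manifold. If $\Aut M$ has dimension at least $7$
and rank at most $2$, then $M$ is the homogeneous $S^6$, $\CP^3$ or $F(1,2)$.
\end{prop}

\begin{proof}
The Lie algebra is $\mathfrak{su}(3)$, $\mathfrak{sp}(2)$ or $\mathfrak g_2$.
Suppose that the action is not transitive. A principal stabiliser fixes a normal
vector, so it lies in $SU(2)$, and $\dim\Aut M\leq5+3$. The algebra is therefore
$\mathfrak{su}(3)$ and the cohomogeneity is one. By \cite{PS}, a simple group acts
with cohomogeneity one only if $M$ has constant curvature. But every NK structure
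on the round sphere is invariant under a copy of $G_2$ \cite{But}, a contradiction. So $M$ is
homogeneous. Butruille's theorem applies, and $S^3\times S^3$ is excluded since its
group has rank 3.
\end{proof}

Now let $M$ be closed and toric under $T=\R^3/\Lambda$. A stabiliser $H$ is an
abelian subgroup of $SU(3)$ which fixes the complex span of the tangent space of
the orbit. Since $\dim H\leq2$, this span is non-zero, so $H\subset SU(2)$ and
$\dim H\leq1$. If $H\neq1$, the span is a complex line. Then $H$ is a circle
$\R k/\Z k$ acting on the normal space $\mathbb C^2$ with weights $(1,-1)$.
There are thus finitely many non-free orbits, with primitive vectors
$k_1,\dots,k_l$. Dixon \cite[Theorem 1.1]{Dix} proved that $M/T$ is
homeomorphic to $S^3$.

\begin{prop}\label{topology}
The closed toric NK manifold $M$ is simply connected if and only if the $k_i$
generate $\Lambda$. In that case $l\geq4$ and $M$ is diffeomorphic to $M_{l-4}$.
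\end{prop}

\begin{proof}
Removing the non-free orbits changes neither $\pi_1$ nor $\pi_2$, and leaves a
principal bundle over $S^3$ minus $l$ points. If $l=0$ then $\pi_1(M)=\Lambda$.
Otherwise the homotopy sequence reads
\[
0\to\pi_2(M)\to\Z^{l-1}\to\Lambda\to\pi_1(M)\to0,
\]
and a small sphere around the $i$-th point is sent to $\pm k_i$. This proves the
first claim. If $\pi_1(M)=0$ then $H_2(M)=\Z^b$ with $b=l-4$, and the homology
has no torsion. There is no fixed point, so $\chi(M)=0$ and $b_3=2b+2$.

Since $H^1(M)=0$, every class in $H^2(M)$ extends to equivariant cohomology. So
does $p_1(M)$. By the localisation formula \cite{AB}, the cubic form on $H^2(M)$
and the pairing of $p_1$ with $H^2(M)$ vanish. Also $M$ is spin. By Wall
\cite{Wall}, a closed simply connected spin six-manifold with torsion-free
homology is determined up to diffeomorphism by $H^2$, $b_3$, the cubic form and
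$p_1$. These invariants agree with those of $M_b$.
\end{proof}

\section{The toric equation}

For $\R^3$-valued forms we combine the scalar and vector products with the wedge
product, and write $[a,b,c]=a\cdot(b\times c)$. Given a function $\varphi(x)$ on an
open subset of $\R^3$, called a potential, put
\[
y=\nabla\varphi,\quad C=\nabla^2\varphi,\quad t=\varphi-x\cdot y,\quad
q=C(x,x),\quad \E=\det C-q-\tfrac83t .
\]
Note that $dt=-x\cdot dy$. Where $t>0$, let $\e$ be either root of
$t=\frac38\e^2$, and put
\[
F_*=\frac2{9\e^3}\big(dy\times dy-[x,dx,dx]\,x\big)=\frac4{9\e^3}\,A\,{*dx},
\qquad A=\cof C-x\otimes x .
\]
From $\dv A=-4x$ and $A\nabla t=-(\det C-q)x$ we get
\begin{equation}\label{dFstar}
dF_*=\frac{2\E}{3t\e^3}\;x\;dx_1\wedge dx_2\wedge dx_3 .
\end{equation}
The next lemma is due to Moroianu and Nagy \cite{MN}. We check it in order to fix
the constants.

\begin{lemm}\label{local}
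Suppose that $\E=0$, $t>0$ and $C>0$. Let $\theta_*$ be a connection with
curvature $F_*$ on a principal $T$-bundle, and put $\gamma=-dx/(3\e)$. Then
\[
\omega=\theta_*\cdot C\gamma+\tfrac12[x,\theta_*,\theta_*]+\tfrac12[x,\gamma,\gamma],
\qquad
\psi_++i\psi_-=i\e\bigwedge_{j=1}^3(\theta_*^j+i\gamma^j)
\]
is an NK structure. On the generators $\xi_j$ of the action,
$g(\xi_i,\xi_j)=C_{ij}$, and $\omega(\xi_i,\xi_j)=x_k$ for $(i,j,k)$ cyclic.
\end{lemm}

\begin{proof}
In the coframe $\theta_*+i\gamma$, the Hermitian matrix of $\omega$ has eigenvalues
$1$ and $1\pm\sqrt{q/\det C}$ relative to $C$. It is positive, with determinant
$\e^2$, so we have an $SU(3)$-structure. Put $\beta=C\gamma$. The forms $\e\beta$ and
$\e\gamma$ are closed, and
\[
d\e=4\,x\cdot\beta,\qquad F_*=\tfrac2\e\big(\beta\times\beta-[x,\gamma,\gamma]x\big),
\qquad x\times F_*=-\tfrac4\e(x\cdot\beta)\wedge\beta=d\beta .
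\]
Sort (\ref{NK}) by degree in $\theta_*$. In degrees $2,1,0$ the first equation
reads $dx=-3\e\gamma$, then $x\times F_*=d\beta$, then
$4(3\det C-q)-9\e^2-8q=3\e^2$, which is $\E=0$. In degrees $3$ and $2$ the second
equation is the formula for $d\e$ and the formula for $F_*$. In degree $1$ both
sides equal $-4(\theta_*\cdot Cx)\wedge\gamma^{123}$.
\end{proof}

These formulas break down on the \emph{equator} $\e=0$. Near it write $x=\rho n$
with $n\in S^2$, and take $(\e,n)$ as coordinates; this is possible where $q>0$,
because $\rho\,\partial_\rho t=-q$. A prime will always denote the derivative in
$t$ at fixed $n$, so that
\[
f'=\frac4{3\e}f_\e,\qquad f_{\e\e}=\tfrac32tf''+\tfrac34f' .
\]
The prime preserves smooth functions which are even in $\e$. The new unknown is
$h=n\cdot y$. From $dt=-x\cdot dy$ we obtain
\[
\rho=-1/h',\qquad y=hn+\nabla h,
\]
where $\nabla$ now refers to $S^2$. Let $D$ be the symmetric bilinear operator with
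$D(h,h)=\det(\nabla^2h+h)$, and put
\[
S=D(h,h),\qquad p=\rho^4,\qquad v=-p'=-4\rho^5h'',\qquad R=S-p-\tfrac23tv .
\]
We have $v=4p/q$, and $\nabla^2h+h$ is $\rho$ times the Schur complement of
$C(n,n)$ in $C$. Hence $S=p\det C/q$ and $R=(p/q)\E$. Conversely, a function $h$
with $h'<0$, $v>0$ and $\nabla^2h+h>0$ defines local potentials with $C>0$ off the
equator.

The cofactor matrix $U$ of $\nabla^2h+h$ is divergence free, so
$2D(h,\cdot)=\dv(U\nabla\,\cdot)+\operatorname{tr}U$ is formally self-adjoint on $S^2$. Let
$\sigma$ be the area form. Let
\[
\A=\tfrac{16}9\rho^5\partial_\e^2+2D(h,\cdot),
\]
and let $\A^*$ be its formal adjoint for $d\e\,\sigma$. Rewriting $R$ and
differentiating gives
\begin{align}
R&=S+\tfrac{16}9\rho^5h_{\e\e}+\tfrac13\rho^4,\label{A}\\
R'&=\A h'+\big(\tfrac{80}9\rho^6h_{\e\e}+4\rho^5\big)h'',\label{B}
\end{align}
and $R''=4\N$ off the equator, where
\begin{equation}\label{C}
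4\N=S''-\tfrac49v_{\e\e}=\A^*h''+2D(h',h').
\end{equation}
The equation $R=0$ is singular at $\e=0$, but (\ref{A})--(\ref{C}) form a regular
elliptic system for $(h,h',h'')$. This is the classical device for raising the
index of an Euler--Poisson--Darboux operator. We shall allow $\N$ to be a measure on
the equator.

Let $d_n$ be the differential along $S^2$, and put
\begin{equation}\label{F}
a=\tfrac13\,y'\times d_ny,\qquad F=\tfrac19v_\e\,n\,\sigma+\tfrac34\,d\e\wedge a' .
\end{equation}
Since $d_ny\times d_ny=2Sn\sigma$, we have $d_na=\frac13S'n\sigma$. So for every
smooth even $h$ with $h'<0$,
\begin{equation}\label{dF}
dF=-\N\,n\;d\e\wedge\sigma .
\end{equation}

\begin{lemm}\label{equator}
Let $h$ be smooth and even, with $R=0$, $h'<0$, $v>0$ and $\nabla^2h+h>0$. Then
$F=F_*+d(a/\e)$. Let $\theta$ be a smooth connection with curvature $F$. The
structure defined by $\theta_*=\theta-a/\e$ extends to an NK structure across the
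equator, and
\begin{align}
\omega&=\tfrac12[x,\theta,\theta]+\tfrac14\,d\e\wedge(y'\cdot\theta)-\frac v{36\rho}\,\sigma,
\label{omega}\\
3\psi_+&=\tfrac12[dx,\theta,\theta]+\frac v{16p}\,d\e\wedge(d_ny\cdot\theta)
+\frac{v\rho_\e}{36\rho^2}\,d\e\wedge\sigma .\label{psi}
\end{align}
\end{lemm}

\begin{proof}
Whether or not $R=0$, substituting $dy=d_ny+y'dt$ gives
\begin{equation}\label{Fstar}
F_*=\frac4{9\e^3}(S-p)\,n\,\sigma+\frac1{\e^2}\,d\e\wedge a .
\end{equation}
If $R=0$ then $S-p=\e^2v/4$ and $3S'=\e v_\e-v$, which proves the first claim.
Formula (\ref{omega}) follows on substituting for $\theta_*$ and using
$a\times x=-\frac13d_ny$ and $a\cdot dy=-\frac{2S}{3\rho}\sigma$. Its differential is
(\ref{psi}), because
$x\times F=\frac14d\e\wedge d_ny'+\frac v{16p}d\e\wedge d_ny$.

Both forms are smooth. The form $\omega$ is non-degenerate, since $v>0$ and
$x\cdot y'=-1$. Hitchin's quartic invariant of $\psi_+$ is a fixed negative
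multiple of $(\omega^3)^2$ off the equator, hence on it. So $\psi_+$ stays stable,
and $J$, $\psi_-$, $g$ extend smoothly. The metric is non-degenerate, and
therefore positive by continuity.
\end{proof}

\section{The Lie group $S^3\times S^3$}

The homogeneous structure on $S^3\times S^3$ is given by Lemma \ref{local} with
\[
\varphi_0=3+|x|^2+x_1x_2x_3/\sqrt3
\]
(see \cite{MN} and \cite{Dix}). Put $x=-\sqrt3\,c$. Let $G$ be the symmetric matrix
with diagonal entries $1$ and $G_{ij}=c_k$ for $\{i,j,k\}=\{1,2,3\}$. Then
\[
t=3\det G,\qquad C=3I-G,\qquad q=6|c|^2-18c_1c_2c_3 .
\]
On the convex body $\mathcal D=\{G\geq0\}$ we have $C>0$, except at the four
points where $G$ has rank one. Their directions $n_1^0,\dots,n_4^0$ form a regular
tetrahedron. Along each ray of $\mathcal D$, $t$ decreases strictly from $3$ to $0$.

Let $B\simeq S^3$ be the double of $\mathcal D$, with $\e\geq0$ on one copy and
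$\e\leq0$ on the other. Its smooth structure is given by $x$ inside each copy and
by $(\e,n)$ away from the two centres $x=0$. We call $\{t<\frac12\}$ the \emph{collar}.
Let $h_0$ be the function $h$ of $\varphi_0$.

\begin{lemm}\label{background}
On the collar, $h_0$ is of Sobolev class $H^4$, with $h_0'<0$ and
$\nabla^2h_0+h_0>0$. Off the four points $(0,n_i^0)$ it is smooth and $v>0$. Near
these points $v$ is comparable to the inverse of the distance $r$ to them.
\end{lemm}

\begin{proof}
Only the four points need attention. With $P=-n_1n_2n_3$ we have
$t=3-\rho^2+2P\rho^3/\sqrt3$. For $n$ near $n_i^0$, this function of $\rho$ has a
non-degenerate minimum at $\rho_c=1/(\sqrt3P)$, with value $t_c=3-1/(9P^2)$. The
function $Q=\frac38\e^2-t_c(n)$ has a non-degenerate minimum, equal to $0$, at
$(0,n_i^0)$. So $\rho=\rho_c-\sqrt Q+\cdots$ and $h_0$ are analytic in
$(\sqrt Q,n)$, and $v$ is comparable to $Q^{-1/2}$. As $h_0'$ is bounded,
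$h_0=f_1+Q^{3/2}f_2$ with $f_1,f_2$ smooth. Its fourth derivatives are thus bounded
by a multiple of $1/r$, which is square integrable. Finally $S\geq p>0$, so
$\nabla^2h_0+h_0$ remains definite at the four points.
\end{proof}

We need a single unknown which is $h$ on the collar and $\varphi$ near the
centres. Put $s=1/\rho$. A potential defines a Legendrian submanifold for the form
\[
d\varphi-y\cdot dx=dt+x\cdot dy=\rho\,(dh+s\,dt-y\cdot dn).
\]
Take a smooth non-decreasing function $\chi(t)$ which vanishes exactly for $t\leq1$
and equals $1$ for $t\geq2$. On $\{t<3,\ s>0\}$ let
$\lambda=(1-\chi)t+\chi\,(s+3)$. The two partial derivatives of $\lambda$ are
non-negative and never both zero, and its level sets are connected arcs. Let
$\kappa(t,s)$ be a smooth primitive of $s\,dt$ along these arcs, chosen so that
$\kappa=0$ for $t\leq1$ and $\kappa=st$ for $t\geq2$, $s\geq1$. Then
$s\,dt=d\kappa+\tilde s\,d\lambda$ for a function $\tilde s$, and
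$(\lambda,\tilde s)$ are coordinates because $d\tilde s\wedge d\lambda=ds\wedge dt$.
With $u=h+\kappa$, the contact form becomes
$\rho\,(du+\tilde s\,d\lambda-y\cdot dn)$.

Both $t$ and $s$ decrease along the rays of $\mathcal D$, so $(\lambda,n)$ are
coordinates inside $\mathcal D\setminus\{0\}$. The Legendrian of $\varphi_0$ is
therefore the 1-jet of a function $u_0(\lambda,n)$, and nearby functions give
nearby Legendrians. For $t\leq1$ we have $\lambda=t$ and $u=h$. Near the centres
we have $\lambda=3+1/|x|$ and $u=\varphi/|x|$. Fix a smooth function $\hat\rho(\lambda)>0$,
equal to $1$ for $t\leq1$ and to $|x|$ near the centres. Our unknown is
\[
f=\hat\rho\,(u-u_0).
\]
Thus $h=h_0+f$ on the collar, and $\varphi=\varphi_0+f$ near the centres.

Outside any fixed neighbourhood of the equator, if $f$ is small in $C^2$, then $x$ is a
local coordinate, $t>0$, $C>0$, and $\E$ is a smooth function of the 2-jet of $f$.
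We extend $R$ from the collar to $B$ as $\E$ times a positive factor which passes
from $p/q$ to $1$ in $\{\frac12<t<1\}$. A variation $\dot f$ changes $\varphi$, at
fixed $x$, by $\dot\varphi=\rho\dot f/\hat\rho$. The linearisation of $\E$ has
principal part $\operatorname{tr}(A\nabla^2\dot\varphi)$, and $A>0$ because $q<\det C$. So $R$ is
elliptic.

Let $H^j$ denote the Sobolev space of functions on $B$ which are \emph{even} under
the exchange of the two copies, with norm $\|\cdot\|_j$. The space $H^2$ is an
algebra, contained in $W^{1,6}\subset C^{1/2}$. On the collar the formula
$f'=\frac43\int_0^1f_{\e\e}(\tau\e,n)\,d\tau$ shows that the prime maps $H^j$
continuously to $H^{j-2}$ for $j\geq2$, and $C^2$ to $C^0$. By (\ref{A}),
$f\mapsto R(f)$ is a smooth map from a neighbourhood of $0$ in $H^4$ to $H^2$.
For $\chi\in H^2$ supported in the collar, (\ref{C}) defines
\[
4\langle\N,\chi\rangle=\int\big(h''\A\chi+2D(h',h')\chi\big)\,d\e\,\sigma ,
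\]
and this functional depends smoothly on $f$. Fix a rotation-equivariant
extension operator $E:H^{3/2}(S^2)\to H^2$ from the equator, with values supported
in a smaller collar. We obtain a smooth map
\[
f\mapsto\nu(f)=\N\circ E\in H^{-3/2}(S^2).
\]

\begin{lemm}\label{source}
(i) If $\chi\in H^2$ is supported in the collar and vanishes on the equator, then
\[
\langle\N,\chi\rangle=-\tfrac13\int R'\,(\chi/\e)_\e\,d\e\,\sigma,
\qquad\text{so}\qquad|\langle\N,\chi\rangle|\leq c\|R\|_2\|\chi\|_2 .
\]
In particular $\N=\delta(\e)\otimes\nu$ when $R=0$.

(ii) For small $f$ we have $|\langle\nu(f),n\rangle|\leq c\|R(f)\|_2$.
\end{lemm}

\begin{proof}
(i) If $\chi$ is supported off the equator, this is $R''=4\N$. In general $\chi$
is a limit of such functions, because by evenness its normal derivative also
vanishes on the equator. Moreover $\chi/\e=\int_0^1\chi_\e(\tau\e,n)\,d\tau$ is
bounded in $W^{1,2}$ by $c\|\chi\|_2$.

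(ii) By density we may take $f$ smooth. Let $\zeta(\e)$ be an even cut-off function in the
collar, equal to $1$ near $0$. By (i) it suffices to bound $\langle\N,\zeta n\rangle$.
Since $D(\cdot,n)=0$, and hence $\int D(h',h')n\sigma=0$, this equals
$-\frac19\int\zeta_{\e\e}\,v\,n\,d\e\,\sigma$. Now $\e^2v/4=S-p-R$. By
(\ref{Fstar}), $\int(S-p)n\sigma$ is $9\e^3/4$ times the flux of $F_*$ through a
level sphere of $\e$. On the support of $\zeta_{\e\e}$, Stokes' theorem and
(\ref{dFstar}) bound this flux by $c\sup|R|$.
\end{proof}

\section{The singular orbits}

\begin{prop}\label{completion}
Let $k_1,\dots,k_l$ be distinct primitive vectors of a lattice $\Lambda$. Suppose that
$R(f)=0$ and $\nu(f)=\sum|k_i|\delta_{k_i/|k_i|}$. If $\|f\|_4$ is smaller than a
universal constant, then $f$ defines a closed NK manifold with the properties
stated in Theorem \ref{exist}.
\end{prop}

Suppose for the moment only that $f$ is small, $R(f)=0$, and
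$\nu(f)=\sum m_i\delta_{n_i}$ with finitely many real $m_i$. We call the points
$(0,n_i)$ \emph{poles}.

Near a point of the equator, rotated to $e_3$, we use the chart $X=(z_1,z_2,1)$.
Extend $h$ homogeneously with degree one in $n$, and evaluate it at $X$. The
formulas of Section 3 keep their form, with $n$, $\rho$, $\sigma$, $S$ replaced by
$X$, $x_3$, $dz_1\wedge dz_2$, $\det h_{zz}$, and with $y=(h_z,\,h-z\cdot h_z)$. They
are covariant under the elements of $SL(3,\R)$ which preserve the ray of $e_3$ and the plane
$x_3=0$. On the equator $S=p$. Using such an element, we arrange that the second
order Taylor polynomial of $h$ at a given pole is
\[
P=\tfrac12|z|^2-t
\]
up to an affine function of $z$, which plays no role and which we drop. Then
$\N=m\delta_0$, where by (\ref{dF}) $me_3$ is the vector $m_in_i$ in the new basis. Put
\[
w=(2z_1,2z_2,\tfrac32\e),\qquad r=|w|,\qquad V=\frac m{4\pi r}.
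\]
We write $O(r^a)$ for a function whose derivatives of each order $j$ are bounded by
$c_jr^{a-j}$, or for a form with such coefficients in the $dw_i$. On even
functions the prime lowers $a$ by $2$.

\begin{lemm}\label{expansion}
The solution is smooth off the poles. At a pole, for every $\alpha\in(\frac12,1)$,
\begin{gather*}
h=P+O(r^{2+\alpha}),\qquad h''=-6V+O(r^{2\alpha-2}),\qquad v=24V+O(r^{2\alpha-2}),\\
F^1,F^2=O(r^{\alpha-2}),\qquad F^3={*dV}+O(r^{2\alpha-3}),
\end{gather*}
where $*$ is the Euclidean star in $w$.
\end{lemm}

\begin{proof}
Outside the collar we have a $C^{2,1/2}$ solution of a smooth elliptic equation.
In the collar we argue locally. The operator $\A$ is elliptic with $C^{1/2}$
coefficients. Suppose that $h''\in L^s$ with $s\geq2$, and that $\A^*h''\in L^{s_1}$, where a
measure is allowed if $s_1=1$. Then
\[
h''\in L^{s_2}\qquad\text{whenever}\qquad
\frac1{s_2}>\max\Big(\frac1s-\frac13,\ \frac1{s_1}-\frac23,\ 0\Big).
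\]
This is the dual of the $W^{2,s_2/(s_2-1)}$ estimate for $\A$: test against a
cut-off of the solution of a Dirichlet problem on a small ball, and use the Sobolev
embeddings.

Starting from $s=2$, $s_1=1$, equation (\ref{C}) gives $h''\in L^s$ for all $s<3$.
Then (\ref{B}) gives $h'\in W^{2,s}$, so the first derivatives of $\rho$ lie in every
$L^s$, $s<\infty$. Differentiating (\ref{A}) once, we get $h\in C^{2,\alpha}$ for all
$\alpha<1$. Off the poles we may now take $s_1$ close to $\frac32$, and so
$h''\in L^s$ for all finite $s$. Equations (\ref{B}), (\ref{A}), (\ref{C}) then give
in turn $h'\in W^{2,s}$, $h\in W^{4,s}$ and $h''\in W^{2,s}$. Each further round of
Schauder estimates gains two derivatives. So $h$ is smooth off the poles.

At a pole, the functions $h_\tau(w)=\tau^{-2}h(\tau w)$ solve the same equations
on a fixed annulus. As $\tau\to0$ they are bounded in $H^4$, and
$|h_\tau-P|_{C^2}\leq c\tau^\alpha$. The estimates above bound them in every $C^j$ on a
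smaller annulus. Since $\alpha<1$ is arbitrary, interpolation gives
$h=P+O(r^{2+\alpha})$.

Hence $\rho=1+O(r^\alpha)$ and $h''=O(r^{\alpha-2})$, and the coefficients of
$\A-4\Delta_w$ are $O(r^\alpha)$. The Jacobian of $w$ is $6$, so (\ref{C}) becomes
\[
\Delta_wh''=6m\,\delta(w)+O(r^{2\alpha-4}).
\]
This holds as an equation of distributions because $2\alpha-4>-3$. The Newtonian
potential of the remainder is $O(r^{2\alpha-2})$, which gives $h''$ and $v$. Finally
\begin{gather*}
3a_1=dz_2+O(r^\alpha),\qquad 3a_2=-dz_1+O(r^\alpha),\\
3a_3=h'_{z_1}dz_2-h'_{z_2}dz_1+O(r^{2\alpha-1}),
\end{gather*}
and (\ref{F}) gives the expansion of $F$.
\end{proof}

The smallness of $\|f\|_4$ controls $v$ only in $L^2$. Its sign comes from the
sign of the masses.

\begin{lemm}\label{positive}
If all $m_i>0$ and $\|f\|_4$ is smaller than a universal constant, then $v>0$ on the
collar minus the poles.
\end{lemm}

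\begin{proof}
Let $W=-h''=v/(4\rho^5)$. For symmetric $2\times2$ matrices, one of them positive
definite, the square of the mixed determinant is at least the product of the
determinants. So, off the poles,
\[
\A^*W=2D(h',h')\leq\frac{S'^2}{2S}=\frac{\e S'\,v_\e-S'v}{6S}.
\]
Here $S'$ is bounded in $L^2$, while $\e S'=\frac43S_\e$ and $\rho_\e$ are bounded in
$L^6$. With derivatives taken in all three variables, we thus have
\[
\dv(b_0\nabla W+b_1W)+b_2\cdot\nabla W+b_3W\leq0,
\]
where $b_0$ is uniformly positive, $b_1,b_2$ are bounded in $L^6$, and $b_3$ is
bounded in $L^2$. The bounds do not depend on $f$.

Given $\e_0>0$, we have $W>0$ on $\{|\e|\geq\e_0\}$ when $f$ is small enough in $C^2$.
Also $W\to+\infty$ at the poles. So $W_-=\max(-W,0)$ is Lipschitz and is supported
in $\{|\e|\leq\e_0\}$, away from the poles. Testing with $W_-$ gives
\[
\|\nabla W_-\|_{L^2}^2\leq c\|W_-\|_{L^4}^2\leq c\,\e_0^{1/6}\|W_-\|_{L^6}^2
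\leq c\,\e_0^{1/6}\|\nabla W_-\|_{L^2}^2 .
\]
For a small universal $\e_0$ this forces $W\geq0$. The strong maximum principle
then gives $W>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{completion}]
Let $B^\circ$ be $B$ minus the poles, and let $\zeta$ be as in Lemma \ref{source}. The
form $F_*+d(\zeta a/\e)$ is smooth and closed on $B^\circ$, and equals $F$ near the
equator. By Lemma \ref{expansion} its period around the $i$-th pole is
$\pm k_i\in\Lambda$. These spheres generate $H_2(B^\circ)$, so the form is the
curvature of a connection $\theta$ on a principal $T$-bundle $M^\circ\to B^\circ$. With
$\theta_*=\theta-\zeta a/\e$, Lemmas \ref{local}, \ref{equator} and \ref{positive}
give an invariant NK structure on $M^\circ$.

Fix a pole and take $\alpha=\frac34$. A closed 2-form which is $O(r^a)$, $a>-2$,
has a primitive which is $O(r^{a+1})$, by radial integration. Since $me_3$ is primitive,
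$T$ is the product of a two-torus $T^2$ and the circle $\R e_3/m\Z e_3$. Over a
punctured ball, $M^\circ$ is therefore $T^2$ times the Hopf bundle
$\R^4\setminus0\to\R^3\setminus0$, with
\[
\theta^j=d\vartheta_j+O(r^{-1/4})\quad(j=1,2),\qquad
\theta^3=\theta_0+c_1d\vartheta_1+c_2d\vartheta_2+O(r^{-1/2}).
\]
Here $\vartheta_1,\vartheta_2$ are linear coordinates on $T^2$, the $c_j$ are constants, and
$\theta_0$ is the Hopf connection of period $m$, so $d\theta_0=*dV$. The metric
$V|dw|^2+V^{-1}\theta_0^2$ is the flat metric of $\R^4$, with parallel
hyperk\"ahler forms $\Omega_i=dw_i\wedge\theta_0+V\,dw_j\wedge dw_k$ \cite{GH}.

Add the torus $T^2\times\{0\}$. In the flat product metric, the distance $\dist$ to
it is a multiple of $r^{1/2}$, the length of $dw_i$ is comparable to $r^{1/2}$, and that of
$\theta_0$ to $r^{-1/2}$. For $j=1,2$, Lemma \ref{expansion} gives
\begin{gather*}
dx_j=dz_j+O(r^{3/4}),\quad d_ny_j=dz_j+O(r^{3/4}),\quad y_j'=O(r^{-1/4}),\\
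dx_3=O(r^{-1/4}),\quad d_ny_3=O(r),\quad y_3'=-1+O(r^{3/4}).
\end{gather*}
Substituting in (\ref{omega}) and (\ref{psi}), we find
\[
\omega=d\vartheta_1\wedge d\vartheta_2-\tfrac16\Omega_3+\cdots,\qquad
\psi_+=\tfrac16(d\vartheta_1\wedge\Omega_2-d\vartheta_2\wedge\Omega_1)+\cdots .
\]
The remainders have norm at most $c\,\dist^{1/2}$, and their first derivatives have
norm at most $c\,\dist^{-1/2}$. The leading terms form a constant $SU(3)$-structure.

Doing this at each pole, we obtain a closed manifold $M=M^\circ\cup Z$, where $Z$
is a union of $l$ tori of codimension four. It has a continuous $SU(3)$-structure of class
$W^{1,7}$. The equation $\mathrm{Ric}=5g$ holds weakly on $M$, as one sees by cutting
off near $Z$. Since $7>6$, harmonic coordinates exist, they are $C^1$-compatible
with the given ones, and $g$ is smooth in them \cite{DK}, \cite[Chapter 3]{Tay}.
We give $M$ this smooth structure. Equations (\ref{prolong}) also hold weakly on
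$M$, so $\omega$ and $\psi_+$ are smooth. The torus acts by isometries, hence
smoothly, with the required stabilisers.

By (\ref{omega}), the volume form over the collar is
$\pm\frac v{144\rho}\,d\e\wedge\sigma\wedge\theta^{123}$, and $v$ is bounded in $L^2$.
Outside the collar the density is uniformly bounded. This gives the bound on the volume.
\end{proof}

We apply this to $f=0$. By Lemma \ref{background}, $\N$ is then supported at
four points. Derivatives of Dirac masses do not belong to $H^{-2}$ in dimension
three, so by symmetry
\[
\nu(0)=m_0\sum_{i=1}^4\delta_{n_i^0}.
\]
Comparing Lemmas \ref{background} and \ref{expansion} gives $m_0>0$. Take for
$\Lambda$ the lattice generated by the $m_0n_i^0$. By Proposition \ref{topology}, the resulting closed manifold is
simply connected. It has an open set isometric to an open set of the homogeneous
$S^3\times S^3$. Einstein metrics are analytic \cite{DK}, so it is the homogeneous
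$S^3\times S^3$.

\section{The linearised equation}

Let $\mathcal L:H^4\to H^2\times H^{-3/2}(S^2)$ be the derivative of $(R,\nu)$ at
$f=0$. A dot denotes the variation in a direction $\eta\in H^4$.

\begin{lemm}\label{index}
The operator $\mathcal L$ is Fredholm of index zero.
\end{lemm}

\begin{proof}
On the collar, the functions $(1-\tau)h_0+\tau(1-t)$, $0\leq\tau\leq1$, satisfy $h'<0$
and $\nabla^2h+h>0$. Linearise $(R,\nu)$ at them. Extend the first component to a
continuous family $L_\tau$ of operators on $B$, elliptic with smooth coefficients
off the equator. We do this so that the resulting family $\mathcal L_\tau$ starts at
$\mathcal L$, and so that $\mathcal L_1$ commutes with rotations of $n$ at fixed $\lambda$.

Let $\eta$ be supported in the collar. Equations (\ref{A})--(\ref{C}) give
\[
\dot R=\A\eta+c_1\eta',\qquad \dot R'=\A\eta'+c_2\eta''+K_1\eta,\qquad
4\dot\N=\A^*\eta''+K_2\eta+4D(h',\eta'),
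\]
with $c_1,c_2\in H^2$ and $\|K_1\eta\|_0+\|K_2\eta\|_{-2}\leq c\|\eta\|_{C^2}$. The
last term is bounded from $H^4$ to $L^1$, hence compact into $H^{-2}$. The operator
$\A$ has coefficients in $H^2$, so it satisfies the elliptic estimates from $H^4$ to $H^2$ and
from $H^2$ to $L^2$. By duality $\A^*$ satisfies the one from $L^2$ to $H^{-2}$. Up to
norms of compact operators applied to $\eta$, we therefore have
\[
\|\eta\|_4\leq c(\|\dot R\|_2+\|\eta'\|_2),\quad
\|\eta'\|_2\leq c(\|\dot R\|_2+\|\eta''\|_0),\quad
\|\eta''\|_0\leq c\|\dot\N\|_{-2}.
\]
The identity in Lemma \ref{source}(i) holds for every even $h$ of class $H^4$ with $h'<0$.
Its linearisation bounds $\|\dot\N\|_{-2}$ by $c\|\mathcal L_\tau\eta\|$. Adding interior estimates by
a partition of unity, we see that each $\mathcal L_\tau$ has finite-dimensional
kernel and closed range. The index is thus independent of $\tau$.

The operator $\mathcal L_1$ splits over the spherical harmonics $Y(n)$. On the collar
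\[
L_1\eta=\tfrac{16}9\Big(\eta_{\e\e}-\frac4\e\eta_\e\Big)+(1-t)(\Delta_{S^2}+2)\eta .
\]
For fixed $Y$ this is an ordinary differential operator, even in $\e$, with
exponents $0$ and $5$ at $\e=0$. Its solutions for $\e>0$ are $f_1+\e^5f_2$ with
$f_1,f_2$ smooth and even, and all of them extend evenly in $H^4$. Exactly one line
of solutions is regular at the centre. So $L_1$ has a one-dimensional kernel on
this mode.

It is also onto. Indeed, let the right-hand side be smooth, and polynomial in $\e^2$
near the equator. Solve near the centre and continue by the differential equation.
Near $\e=0$ the result differs from an even power series solution by a homogeneous
solution, so it lies in $H^4$. Such right-hand sides are dense, and the range is
closed. Finally $\dot\nu$ adds one scalar condition on each mode. So every mode has
index zero, and hence so does $\mathcal L_1$.
\end{proof}

We use the following result \cite[Theorem 4.1]{MNS}, \cite{MS}. \emph{On the homogeneous
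$S^3\times S^3$, every smooth infinitesimal deformation of the $SU(3)$-structure which
solves the linearisation of (\ref{NK}) is the Lie derivative of the structure along
a vector field.}

\begin{lemm}\label{kernel}
The kernel of $\mathcal L$ has dimension at most $3$.
\end{lemm}

\begin{proof}
Let $\mathcal L\eta=0$, so that $\dot R=0$ and $\dot\N=0$. Off the four poles the
coefficients are smooth. If $\eta\in H^j$ locally there, the linearisations of (\ref{C}),
(\ref{B}), (\ref{A}) give in turn $\eta''\in H^{j-2}$, $\eta'\in H^j$ and
$\eta\in H^{j+2}$. So $\eta$ is smooth off the poles.

In the chart at a pole, let $P_\eta$ be the second order Taylor polynomial of $\eta$. Evaluating
$\dot R=0$ at the pole shows that $P_\eta$ solves the equation linearised at $P$.
On a fixed annulus, $\tau^{-2}(\eta-P_\eta)(\tau w)$ has $H^4$ norm at most
$c\tau^{1/2}$. It solves the system linearised at $h_\tau$, with right-hand sides of
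size $\tau^\alpha$ in every $C^j$. The same estimates now give
$\eta=P_\eta+O(r^{5/2})$. Hence, for $j=1,2$,
\[
\dot\rho,\ \dot y_3'=O(1),\quad \dot y_j'=O(r^{-1/2}),\quad
\dot v,\ \dot F^j=O(r^{-3/2}),\quad\dot F^3=O(r^{-5/2}).
\]

The form $\dot F$ is closed, and the periods of $\dot F^1,\dot F^2$ around the pole
vanish by these bounds. For $\dot F^3$, let $\chi$ be an even cut-off function equal to $1$ near
the pole. By (\ref{dF}), $\int d\chi\wedge F^3=\langle\N,\chi\rangle$ for smooth $h$.
By mollification this holds for $h_0+\tau\eta$. Differentiating in $\tau$ shows that
the period of $\dot F^3$ vanishes too. The variation of $F_*+d(\zeta a/\e)$ thus has a
primitive $\dot\theta$ on $B^\circ$. By radial integration, from the pole for $j=1,2$
and from an outer sphere for the third component, we may choose it with
$\dot\theta^j=O(r^{-1/2})$ and $\dot\theta^3=O(r^{-3/2})$.

Varying the formulas of Section 3, we obtain a $T$-invariant infinitesimal NK
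deformation of $(S^3\times S^3)\setminus Z$. By (\ref{omega}),
$|\dot\omega|\leq c\,\dist^{-1}$ and $|d\dot\omega|\leq c\,\dist^{-2}$. So $\dot\omega$,
$\dot\psi_\pm$ and $\dot g$ are all bounded by $c\,\dist^{-2}$. As $Z$ has codimension
four, the linearisations of the first order systems (\ref{NK}) and (\ref{prolong})
hold on $S^3\times S^3$ in the sense of distributions. The linearised Einstein equation
holds as well. It is a differential consequence of these systems, since the Ricci tensor of an
$SU(3)$-structure is expressed by its torsion and the derivative of its torsion \cite{BV}.

Solve the elliptic equation $\dv(L_Xg)=\dv\dot g$ for a distributional vector
field $X$, which is smooth off $Z$. Subtract the Lie derivative of the structure
along $X$. The new $\dot g$ is a divergence-free solution of the linearised Einstein
equation, so it is smooth. The linearisation of (\ref{prolong}) then shows that the
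new $\dot\omega$ and $\dot\psi_+$ are smooth. By the result quoted above, the original
deformation is a Lie derivative along some field $X$, smooth off $Z$. Averaging
makes $X$ invariant under $T$.

By the last sentence of Lemma \ref{local}, $\dot x=X(x)$ and $\dot C=X(C)$. So the
variation of $C$ at fixed $x$ vanishes, and $\dot\varphi$ is affine inside
$\mathcal D$. The equation $\dot\E=0$ makes its constant term zero. Since
$\dot\varphi$ determines $\eta$, the lemma follows.
\end{proof}

\begin{prop}\label{solve}
For every $\mu\in H^{-3/2}(S^2)$ close to $\nu(0)$ with $\langle\mu,n\rangle=0$, there is
$f\in H^4$ with $R(f)=0$ and $\nu(f)=\mu$. Moreover $f\to0$ as $\mu\to\nu(0)$.
\end{prop}

\begin{proof}
Suppose that $\mathcal L\eta=(0,\xi\cdot n)$ with $\xi\in\R^3$. Lemma \ref{source}(ii),
applied to $\tau\eta$ with $\tau\to0$, gives $\langle\xi\cdot n,n\rangle=0$, so
$\xi=0$. By Lemmas \ref{index} and \ref{kernel}, the range of $\mathcal L$ has
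codimension at most $3$. Hence $(f,\xi)\mapsto(R(f),\nu(f)+\xi\cdot n)$ has
surjective derivative at $(0,0)$. The implicit function theorem gives a small
solution of $R(f)=0$, $\nu(f)+\xi\cdot n=\mu$. Pairing with $n$ and using Lemma
\ref{source}(ii) again gives $\xi=0$.
\end{proof}

\section{The connected sums}

\begin{proof}[Proof of Theorem \ref{exist}]
Rotate the tetrahedron so that $\nu(0)=m_0\mu_0$, and multiply $\Lambda$ and the
$k_i$ by $m_0$. The measure $\mu=\sum|k_i|\delta_{k_i/|k_i|}$ is then close to
$\nu(0)$, and $\langle\mu,n\rangle=\sum k_i=0$. Apply Propositions \ref{solve} and
\ref{completion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Use three vertices of the tetrahedron as a basis of $\R^3$, so that the fourth is
$(-1,-1,-1)$. For a large integer $N$ consider the $b+3$ vectors
\[
(N,1,0),\quad(0,N,1),\quad(1,0,N),\quad(1,0,0),\quad(j,j,1)\ \ (2\leq j\leq b),
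\]
together with the negative of their sum. The first two coordinates of this last
vector differ by $1$. So we have $b+4$ distinct primitive vectors with sum zero. The
first, second and fourth generate $\Z^3$.

Divide these vectors by $N$ and take $\Lambda=N^{-1}\Z^3$. As $N\to\infty$, four of
them tend to the vertices and the others tend to $0$. The associated measures
converge weakly to $\mu_0$. They converge in $H^{-3/2}(S^2)$ because $H^{3/2}(S^2)$
embeds compactly in $C^0$. For large $N$, Theorem \ref{exist} gives a closed toric NK
manifold of volume at most $cN^{-3}$. By Proposition \ref{topology} it is
diffeomorphic to $M_b$.
\end{proof}

Propositions \ref{ranktwo} and \ref{topology} show that the list in Theorem
\ref{main} is exhaustive, and that the structures are of the stated kinds. The
four homogeneous spaces and Theorem \ref{infinite} show that every manifold of the
list occurs. This proves Theorem \ref{main}.

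\end{document}
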